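\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ED}{\mathrm{ED}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\polylog}{\operatorname{polylog}}

\title{Local Indexing: Insertion-Deletion Codes Approaching the Singleton Bound with Subpolynomial-Time Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Haeupler and Shahrasbi showed that, over a constant-size alphabet, a $\delta$ fraction of insertions and deletions can be corrected at rate $1-\delta-\eps$, with linear-time encoding and quadratic-time decoding. Later work made the decoder near-linear. These decoders read the whole received word. The known locally decodable codes for insertions and deletions read much less, but lose constant factors in both rate and error tolerance.

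\smallskip

We show that \textbf{local decoding costs nothing in the rate-distance trade-off}. For the entire range of $\delta$ we construct explicit codes of rate $1-\delta-\eps$ over a constant-size alphabet in which \emph{every} message symbol can be recovered from any word within edit distance $\delta n$ in time $2^{O(\sqrt{\log n\log\log n})}$. This matches the bound of Kopparty, Meir, Ron-Zewi and Saraf for Hamming errors. The same codes are encoded and fully decoded in deterministic linear time on a word RAM.

\smallskip

The main tool is \emph{local indexing}. It turns $\delta n$ insertions and deletions into $(\delta+\eps)n$ half-errors, for any $\delta<1$, and computes any requested symbol of the realigned word in polylogarithmic time.
\end{abstract}

\section{Introduction}

One insertion or deletion moves every later symbol of a message, so a receiver must work out where things are before it can work out what they are. Haeupler and Shahrasbi~\cite{HS17} showed that this need not cost any rate. Their main theorem gives, for all $\delta\in(0,1)$ and $\eps>0$, an explicit \emph{insdel code} of rate $1-\delta-\eps$ over an alphabet of size $f(\eps)$ that corrects $\delta n$ insertions and deletions. Encoding takes linear time and decoding quadratic time. By the Singleton bound the rate cannot exceed $1-\delta$. Haeupler, Rubinstein and Shahrasbi~\cite{HRS19} reduced the decoding time to $n\polylog n$, over an alphabet of size $2^{O(\eps^{-4}\log(1/\eps))}$; see the survey~\cite{HS21}.

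Both decoders begin by aligning the entire received word, even if only one message symbol is wanted. For Hamming errors this is unnecessary: there are codes near the Singleton bound whose symbols can be recovered in time $n^{o(1)}$~\cite{KMRS17}. For insertions and deletions, the known local decoders against worst-case errors come from compilers~\cite{OP15,BBGKZ20} that lose a constant factor in rate and tolerate only a small fraction of errors. To our knowledge, no insdel code near the Singleton bound was known to have a decoder making $o(n)$ queries.

This paper strengthens the theorem of~\cite{HS17} by adding such a decoder, and also makes the global decoder linear.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,\frac12]$ there is an alphabet $\Sigma$ with $\log|\Sigma|=O(\eps^{-3}\log\frac1\eps)$ for which the following holds. For every $\delta\in(0,1-\eps)$ and all sufficiently large $n$ there are $k>(1-\delta-\eps)n$, a map $\Enc:\Sigma^k\to\Sigma^n$, a deterministic algorithm $\Dec$ and a randomized oracle algorithm $\Loc$ such that, whenever $\ED(\Enc(m),y)\le\delta n$,
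\[
\Dec(y)=m\qquad\text{and}\qquad \Pr[\Loc^y(i)=m_i]\ge\tfrac23\quad\text{for every } i\in[k].
\]
The code is constructed deterministically in polynomial time, after which $\Enc$ and $\Dec$ run in time $O(n)$. The algorithm $\Loc$ needs no preprocessing and runs in time $2^{O(\sqrt{\log n\log\log n})}$.
\end{theorem}

\begin{table}[h]
\centering
\begin{tabular}{||l|c c c c||}
\hline
Code & Error fraction & Rate & Whole message & One symbol\\
\hline\hline
\cite{HS17} & any $\delta$ & $1-\delta-\eps$ & $O(n^2)$ & not local\\
\cite{HRS19} & any $\delta$ & $1-\delta-\eps$ & $n\polylog n$ & not local\\
\cite{OP15,BBGKZ20} with \cite{KMRS17} & small constant & $\Omega(1)$ & $n^{O(1)}$ & $n^{o(1)}$\\
Theorem~\ref{thm:main} & any $\delta$ & $1-\delta-\eps$ & $O(n)$ & $n^{o(1)}$\\
\hline
\end{tabular}
\caption{Decoding times of insdel codes over constant-size alphabets.}
\end{table}

The rate is optimal up to $\eps$, and the times of $\Enc$ and $\Dec$ are optimal up to constant factors. Two other parameters fall short of what one would want. First, the known lower bound on the alphabet size is only $2^{\Omega_\delta(1/\eps)}$~\cite{HSS18}, and we do not reach it. Second, we do not achieve polylogarithmic query complexity. We do prove that insertions and deletions are no obstacle to it: polylogarithmic local decoding near the Singleton bound is possible \emph{if and only if} it is possible for high-rate binary codes under bit flips (Corollary~\ref{cor:equiv}).

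\subsection{High-level Overview and Intuition}

\subsubsection{From Positions to Indices, and Back}

As in~\cite{HS17}, we attach a fixed index string to every codeword. An indexing algorithm guesses, for each received position, the index at which that symbol was sent. We arrange that this guess depends only on a window of $O(\log n)$ received symbols.

A local decoder needs the opposite direction. It wants the $i$th sent symbol and has to find it. Earlier compilers use a noisy binary search, which relies on most nearby blocks being intact. That is unavailable near the Singleton bound, since almost every symbol may be deleted and no block need be intact. An index string that takes up only an $\eps$ fraction of each symbol must also suffice.

Our search therefore follows several branches. It descends a binary tree over the received word and enters an interval whenever a sample from it suggests an index close to $i$. Two counting arguments make this work. Each interval attracts only a number of targets roughly proportional to its length, so the average target has few branches. And because surviving symbols keep their order, almost all of them lie in intervals that are attractive at \emph{every} scale. Finally, we accept a received symbol for index $i$ only if its own window decodes it to $i$. An inserted symbol can then harm only one index, which keeps the reduction lossless.

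\subsubsection{Keeping the Encoder Linear}

It remains to find a high-rate locally decodable code that can be encoded in linear time. We use the multiplicity codes of~\cite{KSY14,KMRS17}. In suitable local coordinates their systematic encoder consists of Fourier transforms and univariate products, with $O(\log n)$ arithmetic operations per field element. The field elements have far fewer than $\log n$ bits. Encoding many copies side by side in machine words then brings the cost down to a constant per bit.

\subsection{Organization of this Paper}

Section~\ref{sec:def} fixes notation and collects tools. Section~\ref{sec:indexing} defines the local indexing problem and states our solution. Section~\ref{sec:codes} turns this solution into insdel codes and derives Theorem~\ref{thm:main}. The two ingredients are proved afterwards: the index strings in Section~\ref{sec:strings} and the binary base code in Section~\ref{sec:base}.

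\subsection{Related Work}

The reduction to half-errors by indexing, the self-matching property and decoding by repeated matchings are due to Haeupler and Shahrasbi~\cite{HS17}. In~\cite{HS18} they gave index strings for which the index of a received symbol can be guessed from $O(\log n)$ nearby symbols. Section~\ref{sec:forward} is a variant of that direction, organized in windows as in~\cite{HRS19}. Concatenating a Reed--Solomon code with a small greedy insdel code goes back to~\cite{SZ99,GW17}.

Locally decodable codes were formalized by Katz and Trevisan~\cite{KT00}. Ostrovsky and Paskin-Cherniavsky~\cite{OP15} extended them to edit distance. Block, Blocki, Grigorescu, Kulkarni and Zhu~\cite{BBGKZ20} gave another compiler, with query overhead $O(\log^4n)$ and constant-factor losses in rate and error fraction. Their notion of a locally good block is the low-noise counterpart of the covering argument in Section~\ref{sec:search}. Amortized variants in restricted channel models are studied in~\cite{BZ25}.

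On the Hamming side, multiplicity codes and their repair along lines are due to Kopparty, Saraf and Yekhanin~\cite{KSY14}, and Kopparty~\cite{Kop15} gave a near-linear-time systematic encoder. Kopparty, Meir, Ron-Zewi and Saraf~\cite{KMRS17} combined them with the distance amplification of Alon, Edmonds and Luby~\cite{AEL95} to obtain the query complexity in Theorem~\ref{thm:main}. We follow their choice of parameters and their use of amplification. What Section~\ref{sec:base} adds is linear-time encoding and global decoding.

\section{Definitions and Preliminaries}\label{sec:def}

Logarithms are binary and $[n]=\{1,\dots,n\}$. Running times refer to a RAM with $\Theta(\log n)$-bit words and unit-cost arithmetic. We use table lookups on words, so our linear time bounds are not bounds on Boolean circuit size. Constants in time and query bounds may depend on the accuracy parameters $\eps,\gamma,\eta,\tau$. Constants in bounds on alphabet sizes are absolute. Lengths are always assumed sufficiently large.

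\subsection{String Notation and Edit Distance}

The edit distance $\ED(c,y)$ is the least number of insertions and deletions that turn $c$ into $y$. A \emph{monotone matching} between $c$ and $y$ is a set of pairs $(i,p)$ with $c_i=y_p$ that is strictly increasing in both coordinates. If $|c|=n$ and $\ED(c,y)\le\delta n$, then some monotone matching $\mu$ satisfies
\begin{equation}\label{eq:budget}
(n-|\mu|)+(|y|-|\mu|)\le\delta n .
\end{equation}
We use one simple fact twice. If $c$ and $y$ are cut into $a$ and $a'$ consecutive pieces, then a monotone matching connects at most $a+a'$ pairs of pieces. Indeed, the sum of the two piece numbers strictly increases from one connected pair to the next. An oracle query past the end of $y$ returns a blank symbol, which matches nothing.

\subsection{Error Correcting Codes and Samplers}

An erasure counts as one \emph{half-error} and a wrong symbol as two. A code of minimum distance $d$ corrects fewer than $d$ half-errors. A \emph{local decoder} receives an index and oracle access to a corrupted codeword, and returns that message symbol with probability at least $2/3$.

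We need the high-rate form of Spielman's codes. It is obtained by appending to the message a Spielman encoding of its syndrome under a high-rate expander code. Padding with zeros supplies all lengths.

\begin{lemma}[\cite{Spi96,SS96,GI05}]\label{lem:spielman}
For every $\gamma\in(0,\frac12)$ there is $\tau_0\in[\gamma^{O(1)},1)$ such that, for all large $k$ and all integers $k'\in[(1+\gamma)k,(1+2\gamma)k]$, there is a code $\{0,1\}^k\to\{0,1\}^{k'}$ with the following properties. The message is a prefix of the codeword, the code can be constructed in polynomial time, and it can be encoded and decoded from $\tau_0k'$ errors in deterministic time $O(k)$.
\end{lemma}

The next lemma is a standard second-moment sampler. We include a proof because we need to control the two degrees separately.

\begin{lemma}\label{lem:sampler}
There is an absolute constant $c_0$ such that for all integers $D\ge2$ and $B\ge1$ there is a power of two $\Delta$, with $\max(B,D)\le\Delta\le(DB)^{c_0}$, that has the following property. For every $r\ge1$ there is a bipartite graph with $Dr^2$ \emph{blocks} of degree $\Delta$ and $\Delta r^2$ \emph{bundles} of degree $D$. For every function $g$ from bundles to $[0,2]$ and every $a>0$, the average of $g$ over the neighbors of a block exceeds $\E g+a$ for at most a $2/(Da^2)$ fraction of the blocks. The neighbors of a vertex can be listed in time polynomial in $\Delta$ and $\log r$.
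\end{lemma}

\begin{proof}
The Margulis--Gabber--Galil graph on $V=\mathbb Z_r^2$ is given by eight affine permutations. Its normalized adjacency operator $\mathcal A$ has norm at most $5\sqrt2/8<0.9$ on functions of mean zero~\cite[Theorem 8.2]{HLW06}. Choose the least $h$ with $8^h\ge\max(B,D)$ and $0.9^{2h}\le1/D$. Index the $8^h$ products of $h$ generators as $\sigma_u$, $u\in\F=\F_{8^h}$. Put $\Delta=|\F|^2$ and fix $Y\subseteq\F$ of size $D$.

The bundles are $V\times\F^2$ and the blocks are $Y\times V$. For each $t\in Y$, join the bundle $(v,u,u')$ to the block $(t,\pi_t(v,u,u'))$, where $\pi_t(v,u,u')=\sigma_{u+tu'}(v)$. The degrees are as claimed.

Use norms with respect to uniform probability measures. Subtract the mean from $g$, so that $\|g\|\le1$. Let $g_t(v)=\E[g\mid\pi_t=v]$, which has mean zero. Put $X=\sum_t\|g_t\|^2$ and $\phi=\sum_tg_t\circ\pi_t$. For $t\ne t'$ the elements $u+tu'$ and $u+t'u'$ are independent and uniform, so
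\[
|\langle g_t\circ\pi_t,\,g_{t'}\circ\pi_{t'}\rangle|=|\langle\mathcal A^hg_t,\mathcal A^hg_{t'}\rangle|\le\|g_t\|\,\|g_{t'}\|/D .
\]
Hence $\|\phi\|^2\le2X$. Since $X=\langle g,\phi\rangle\le\sqrt{2X}$, we get $X\le2$. Chebyshev's inequality finishes the proof.
\end{proof}

\section{The Local Indexing Problem}\label{sec:indexing}

A string $S$ of length $n$ is sent and a string $y$ is received. The surviving symbols form a monotone matching $\mu$ between $S$ and $y$, unknown to the receiver. For each index $i$ we ask for a set of candidate positions.

\begin{definition}[Placement]
A \emph{placement} is a family $G(1),\dots,G(n)$ of pairwise disjoint, possibly empty, sets of positions of $y$. It \emph{misses} a pair $(i,p)\in\mu$ if $p\notin G(i)$.
\end{definition}

The local indexing problem is to compute a single set $G(i)$ of a good placement without reading much of $y$. Section~\ref{sec:strings} proves the following solution, which places no bound on the number of errors beyond $|y|\le2n$.

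\begin{theorem}\label{thm:index}
For every $\eta\in(0,\frac12)$ there is an alphabet $\Gamma$, whose size is a power of two and at most $\eta^{-O(1)}$, such that for all large $n$ one can construct in polynomial time a string $S\in\Gamma^n$ with the following algorithms. Let $|y|\le2n$ and let $\mu$ be any monotone matching between $S$ and $y$.
\begin{enumerate}
\item[(a)] A deterministic algorithm computes from $y$, in time $O(n)$, a placement that misses at most $\eta n$ pairs of $\mu$.
\item[(b)] Given a seed $u$ of $\polylog n$ bits, an index $i$ and oracle access to $y$, a deterministic algorithm computes a set $G_u(i)$ with $O(\log^2n\,(\log\log n)^2)$ queries, in time $\polylog n$ and without preprocessing. For every $u$ the family $G_u$ is a placement. With probability $1-O(1/\log n)$ over a uniform $u$, it misses at most $\eta n$ pairs of $\mu$.
\end{enumerate}
\end{theorem}

Disjointness is what makes the reduction to half-errors lossless.

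\begin{lemma}\label{lem:half}
Let $c_i=(x_i,S_i)$ for $i\in[n]$, and let $\mu$ be a monotone matching between $c$ and $y$ satisfying~\eqref{eq:budget}. Let $G$ be a placement that misses at most $\eta n$ pairs of $\mu$. Define $z_i$ to be the first component of $y_p$ if $G(i)=\{p\}$, and an erasure otherwise. Then $z$ differs from $x$ by at most $(\delta+2\eta)n$ half-errors.
\end{lemma}

\begin{proof}
Let $g\ge|\mu|-\eta n$ be the number of pairs that are not missed. Let $o_i$ count the positions $p\in G(i)$ with $(i,p)\notin\mu$. By disjointness, $\sum_io_i\le|y|-g$. If $i$ belongs to one of the $g$ pairs, it contributes at most $o_i$ half-errors. Otherwise it contributes at most $1+o_i$. The total is at most $(n-g)+(|y|-g)\le(\delta+2\eta)n$.
\end{proof}

\section{Insdel Codes via Local Indexing Algorithms}\label{sec:codes}

We now turn any high-rate binary locally decodable code into an insdel code near the Singleton bound. The first step is the amplification of~\cite{AEL95}.

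\begin{lemma}\label{lem:ael}
Let $D,B,\Delta,r$ be as in Lemma~\ref{lem:sampler}, and let $\rho,a>0$ with $\rho+a<1$. There is a map of rate at least $1-\rho-a$ from $Dr^2$ blocks, each of $\lceil(1-\rho-a)\Delta\rceil\log\Delta$ bits, to $\Delta r^2$ symbols, each of $D\log\Delta$ bits. Each block can be estimated from $\Delta$ fixed symbols. If there are at most $\rho\Delta r^2$ half-errors, then all but a $2/(Da^2)$ fraction of the estimates are correct.
\end{lemma}

\begin{proof}
Encode each block by a Reed--Solomon code over $\F_\Delta$ of length $\Delta$ and dimension $\lceil(1-\rho-a)\Delta\rceil$. Its distance exceeds $(\rho+a)\Delta$. Send one field element along each edge of the graph, and let the elements arriving at a bundle form one symbol. Estimate a block by Reed--Solomon decoding. Now apply Lemma~\ref{lem:sampler} to the function that counts the half-errors at each symbol.
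\end{proof}

\begin{theorem}\label{thm:compile}
Let $\gamma\in(0,\frac1{20}]$ and $\tau\in(0,1)$. Suppose that for all large $k_0$ there is a binary code $\mathcal B$ with $k_0$ message bits and length at most $(1+\gamma)k_0$ that is locally decodable from $\tau k_0$ errors. Then for every $\delta\in(0,1-10\gamma)$ and all large $n$ there is a code of length $n$ and rate greater than $1-\delta-10\gamma$ that is locally decodable from $\delta n$ insertions and deletions. Its alphabet is $\{0,1\}^\sigma$, where $\sigma=O(\gamma^{-3}\log\frac1{\gamma\tau})$ does not depend on $\delta$.

The code uses $\mathcal B$ with $k_0=\Theta(n)$. Local decoding takes $O(\log^2n\,(\log\log n)^2)$ times as many queries as for $\mathcal B$, and $\polylog n$ times as much time. After polynomial preprocessing, encoding and global decoding take time $O(n)$ plus one call to the encoder of $\mathcal B$ or to its decoder for $\tau k_0$ errors, respectively.
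\end{theorem}

\begin{proof}
Take $S$ and $\Gamma$ from Theorem~\ref{thm:index} with $\eta=\gamma$. We use Lemma~\ref{lem:ael} twice, both times with $a=\gamma$. The first use only serves to keep the final alphabet small. Write $\sigma_j=D_j\log\Delta_j$ for the symbol size of map $j$, and choose
\[
\begin{array}{llll}
\text{map 1:}& D_1=\lceil4/(\gamma^2\tau)\rceil,& B_1=1,&\rho_1=2\gamma;\\[2pt]
\text{map 2:}& D_2=\lceil\max(8\gamma^{-3},\ \gamma^{-1}\log|\Gamma|)\rceil,& B_2=\lceil\sigma_1/\gamma\rceil,&\rho_2=\delta+3\gamma.
\end{array}
\]
Let $n_j$ be the number of output symbols of map $j$ and $k_j$ its number of input bits. Choose the parameter $r$ of map 2 as large as possible subject to $n_2\le n$. Choose that of map 1 as large as possible subject to $n_1\sigma_1\le k_2$. Then $n_2=(1-o(1))n$ and $n_1\sigma_1=(1-o(1))k_2$. Put $k_0=\lfloor k_1/(1+\gamma)\rfloor$.

\emph{Encoding.} Apply $\mathcal B$, map 1 and map 2 in this order, padding with zeros after each step. This gives a word $x$ of length $n$. Output $((x_i,S_i))_{i\in[n]}$. A symbol has $\sigma=\sigma_2+\log|\Gamma|\le(1+\gamma)\sigma_2$ bits, which is of the claimed order. With $k=\lfloor k_0/\sigma\rfloor$ message symbols, the rate is at least
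\[
\frac{(1-\delta-4\gamma)(1-3\gamma)}{(1+\gamma)^2}-o(1)\ \ge\ 1-\delta-9\gamma-o(1).
\]

\emph{Decoding.} Fix $y$ within edit distance $\delta n$ of a codeword and a matching $\mu$ satisfying~\eqref{eq:budget}. Then $|y|\le2n$, and $\mu$ also matches $S$ to the index components of $y$. Suppose we have a placement that misses at most $\gamma n$ pairs. By Lemma~\ref{lem:half}, the word $z$ has at most $(\delta+2\gamma)n\le\rho_2n_2$ half-errors. So at most a $\gamma/4$ fraction of the blocks of map 2 are estimated wrongly.

These blocks have some length $b\ge\gamma\Delta_2\ge\sigma_1$, so each overlaps at most $3b/\sigma_1$ output symbols of map 1. Thus at most $\frac34\gamma k_2/\sigma_1\le\gamma n_1$ of those symbols are wrong, which is at most $\rho_1n_1$ half-errors. Hence at most a $\tau/2$ fraction of the blocks of map 1 are wrong. We obtain the codeword of $\mathcal B$ with at most $\tau k_1/2\le\tau k_0$ errors, and each of its bits is computed from $O(1)$ symbols of $z$.

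The global decoder uses the placement of Theorem~\ref{thm:index}(a), computes this word and decodes $\mathcal B$. The local decoder draws one seed $u$ and uses $G_u$ throughout. Once $u$ is fixed, the estimated codeword of $\mathcal B$ is a fixed word, and with probability $1-o(1)$ it has at most $\tau k_0$ errors. Run the local decoder of $\mathcal B$ on it for each of the $\sigma$ bits of the requested symbol. Taking a majority over $O(\log\sigma)$ runs per bit gives success probability at least $2/3$.
\end{proof}

Section~\ref{sec:base} supplies the code $\mathcal B$.

\begin{theorem}\label{thm:base}
For every $\gamma\in(0,\frac1{20}]$ there is $\tau\ge\gamma^{O(1)}$ such that for all large $k$ there is a binary code with $k$ message bits and length at most $(1+\gamma)k$ with the following properties. After deterministic polynomial preprocessing, it can be encoded and decoded from $\tau k$ errors in time $O(k)$. Without preprocessing, it can be locally decoded from $\tau k$ errors in time $2^{O(\sqrt{\log k\log\log k})}$.
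\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:compile} with $\gamma=\eps/10$ to the codes of Theorem~\ref{thm:base}.
\end{proof}

The transformation also shows where any further progress has to come from.

\begin{corollary}\label{cor:equiv}
The following statements are equivalent.
\begin{enumerate}
\item[(i)] For every $\gamma>0$ there is $\tau>0$ such that for all large $k$ some binary code with $k$ message bits and length at most $(1+\gamma)k$ is locally decodable from $\tau k$ errors with $\polylog k$ queries.
\item[(ii)] For all $\eps>0$ and $\delta\in(0,1-\eps)$ there is $\sigma$ such that for all large $n$ some code over $\{0,1\}^\sigma$ of length $n$ and rate at least $1-\delta-\eps$ is locally decodable from $\delta n$ insertions and deletions with $\polylog n$ queries.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:compile} shows that (i) implies (ii). Conversely, choose $\delta=\eps$ with $1/(1-2\eps)<1+\gamma$, take $n=\lceil k/((1-2\eps)\sigma)\rceil$, and write the code from (ii) in binary. Flipping at most $\delta n/2$ bits moves a codeword by edit distance at most $\delta n$.
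\end{proof}

\section{Locally Searchable Index Strings}\label{sec:strings}

This section proves Theorem~\ref{thm:index}. Put
\[
\beta=1/\lceil30/\eta\rceil,\qquad\theta=\beta^2,\qquad\ell=2/\beta^2,
\]
and let $\Gamma_0$ be an alphabet whose size is the least power of two that is at least $2e^2/\theta^2$.

\subsection{Existence and Construction}

We begin with a small code book whose words resemble neither each other nor shifted copies of themselves.

\begin{lemma}\label{lem:book}
Let $A\ge2$ and $b=\lceil\log(2A)/\theta\rceil$. In time $A^{O_\theta(1)}$ one can find $T_1,\dots,T_A\in\Gamma_0^b$ such that, for all $a,a'\in[A]$, every monotone matching between $T_a$ and $T_{a'}$ has fewer than $\theta b$ pairs $(p,p')$ with $(a,p)\ne(a',p')$.
\end{lemma}

\begin{proof}
Choose the words one at a time. Let $t=\lceil\theta b\rceil$, let the new word be uniformly random, and fix $t$ increasing pairs of positions. They match the new word to a given earlier word with probability $|\Gamma_0|^{-t}$.

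If $p\ne p'$ in every pair, the same probability holds for matching the new word to itself. To see this, view the pairs as edges on $[b]$. They define an order-preserving partial injection without fixed points. Such a map has no cycle, so the edges form a forest.

There are at most $\binom bt^2\le(e/\theta)^{2t}$ choices of pairs. The new word is therefore unsuitable with probability at most $A2^{-t}\le\frac12$. We find a suitable one by exhaustive search.
\end{proof}

The index string depends on an integer $1\le d\le\lceil\log n/\log\log n\rceil$. Let $M=\ell^2d$, and let $P$ be the least prime with $P\ge\max(M,n^{1/d})$. A \emph{name} is a pair $(t,v)\in[M]\times\F_P$. Apply Lemma~\ref{lem:book} with $A=MP$ to get a word $T_{(t,v)}$ of length $b$ for every name. Put $L=Mb$ and $N=\lceil n/L\rceil$. Since $\log A=O((\log n)/d)$, we have $L=O(\log n)$.

For $0\le j<N$, let $f_j\in\F_P[X]$ be the polynomial of degree less than $d$ whose coefficients are the base-$P$ digits of $j$. \emph{Segment} $j$ is the concatenation of the $M$ \emph{tiles}
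\[
T_{(1,f_j(1))}\;T_{(2,f_j(2))}\;\cdots\;T_{(M,f_j(M))}.
\]
Two different segments share fewer than $d$ names. The string $S^{(d)}$ is the concatenation of segments $0,\dots,N-1$, cut off after $n$ symbols.

\subsection{Decoding a Window}\label{sec:forward}

Fix $y$ with $|y|\le2n$ and a monotone matching $\mu$ between $S^{(d)}$ and $y$. We call the pairs of $\mu$ \emph{survivors}. Let $W=2^h$ be the least power of two with $WL\ge2n$, and pad $y$ with blanks to length $WL$. Cut it into \emph{windows} $0,\dots,W-1$ of length $L$, and cut each window into $M$ \emph{cells} of length $b$. Note that
\begin{equation}\label{eq:sizes}
WL\le4n,\qquad NL\le2n,\qquad W\le4N .
\end{equation}
Each window $w$ is processed on its own in three steps.

\begin{enumerate}
\item In each cell, repeat the following as long as possible. Take the lexicographically first name $a$ and monotone matching of size at least $\beta b$ between $T_a$ and the unlabeled positions of the cell. Give the position matched to $T_a[o]$ the label $(a,o)$.
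\item Let $A_w$ be the set of names used in the window. Let $\Lambda_w$ be the set of segments that have at least $\beta M$ of their names in $A_w$.
\item Suppose position $p$ has label $((t,v),o)$ and exactly one $j\in\Lambda_w$ has $f_j(t)=v$. Set $F(p)=jL+(t-1)b+o$ if this is at most $n$. In all other cases leave $F(p)$ undefined.
\end{enumerate}

\begin{lemma}\label{lem:forward}
Every window satisfies $|\Lambda_w|<\ell$. All but at most $18\beta n$ survivors $(i,p)$ satisfy $F(p)=i$.
\end{lemma}

\begin{proof}
Step 1 has at most $1/\beta$ rounds per cell, so $|A_w|\le M/\beta$. If $\Lambda_w$ contained $\ell$ segments, we would have
\[
|A_w|\ge\ell\beta M-\tbinom\ell2d\ge2M/\beta-M/2>M/\beta .
\]
This proves the first claim.

Call the label of a survivor \emph{correct} if it gives the name of the tile it came from and its offset in that tile. Fix a tile of $S^{(d)}$ and a cell, and consider the survivors that connect them. Fewer than $\beta b$ stay unlabeled, since otherwise step 1 would continue. Those that get a wrong label in one round form a matching of the kind bounded in Lemma~\ref{lem:book}, so there are fewer than $\theta b$ of them. Hence at most $\beta b+\theta b/\beta=2\beta b$ lack a correct label. At most $(W+N)M$ tile-cell pairs are connected. By~\eqref{eq:sizes}, at most $12\beta n$ survivors lack a correct label.

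Now fix a segment $j$ and a window $w$, and consider the correctly labeled survivors connecting them for which $F$ fails. If $j\notin\Lambda_w$, they come from fewer than $\beta M$ tiles. If $j\in\Lambda_w$, they come from tiles whose name is shared with another member of $\Lambda_w$, and there are at most $\ell d\le\beta M$ of these. In both cases at most $\beta L$ survivors are affected. At most $W+N$ segment-window pairs are connected, which adds at most $6\beta n$ failures.
\end{proof}

We use two values of $d$.

\emph{Constant $d$.} The code book and a table with the outcome of step 1 for every possible cell can be built in time $A^c$, where $c$ depends only on $\beta$. Fix a constant $d=d_1>c$. Then $A=O(n^{1/d})$, so this takes time $O(n)$. Since $\beta M\ge d$, every member of $\Lambda_w$ is found by interpolating through $d$ of the $O(1)$ names in $A_w$. A window thus costs $O(L)$ time. The sets $F^{-1}(i)$ are computed in time $O(n)$ and form a placement missing at most $18\beta n$ survivors.

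\emph{Large $d$.} For $d=d_2=\lceil\log n/\log\log n\rceil$ we have $P=O(\log n)$ and $b=O(\log\log n)$. The code book and step 1 take time $\polylog n$ by exhaustive search. For step 2 we use the Guruswami--Sudan algorithm~\cite{GS99}. Given $n_0$ distinct points of $\F_P^2$, it lists all polynomials of degree less than $d$ that pass through more than $\sqrt{dn_0}$ of them, in deterministic time polynomial in $n_0$ and $P$. It applies because $\beta M>\sqrt{dM/\beta}$. So a window is processed in time $\polylog n$ without preprocessing.

\subsection{Searching for an Index}\label{sec:search}

Take $d=d_2$. The \emph{nodes} are the dyadic intervals of windows. They form a complete binary tree of height $h$, and each node counts as its own ancestor. Let $R=\lceil2\beta^{-1}\ln\log n\rceil$. The seed $u$ consists of independent uniform $u_1,\dots,u_R\in\{0,\dots,W-1\}$. The \emph{samples} of a node $I$ are the windows $\min I+(u_t\bmod|I|)$ for $t\in[R]$. The node $I$ \emph{accepts} segment $j$ if some sample $w$ and some $j'\in\Lambda_w$ satisfy
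\[
|j'-j|\le|I|/\beta .
\]

To compute $G_u(i)$, let $j$ be the segment containing $i$. Start at the root, and visit both children of each visited node that accepts $j$. If more than
\[
U=12(h+1)R\ell/\beta^2
\]
accepting nodes are met, give up and return the empty set. Otherwise return all positions $p$ in the visited accepting leaves that satisfy $F(p)=i$.

Since $G_u(i)\subseteq F^{-1}(i)$, the family $G_u$ is a placement. The search visits $O(U)$ nodes and processes $R$ windows at each. It therefore makes $O(URL)=O(\log^2n\,(\log\log n)^2)$ queries and takes time $\polylog n$.

\begin{lemma}\label{lem:search}
With probability at least $1-2/(\beta\log n)$, the placement $G_u$ misses at most $30\beta n$ survivors.
\end{lemma}

\begin{proof}
\emph{Few searches give up.} For any seed, a node $I$ accepts at most $R\ell(2|I|/\beta+1)\le3R\ell|I|/\beta$ segments. Summing over the $h+1$ levels and using~\eqref{eq:sizes}, there are at most $12(h+1)NR\ell/\beta=\beta NU$ pairs of a node and a segment that it accepts. So the search gives up for at most $\beta N$ segments. These contain at most $2\beta n$ survivors.

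\emph{Most survivors are visible at every scale.} Let $H$ be the set of pairs $(w,j)$ such that some survivor $(i,p)$ with $F(p)=i$ connects segment $j$ to window $w$. It does not depend on the seed. If $(w,j)\in H$ then $j\in\Lambda_w$. If also $(w',j')\in H$ and $w<w'$, then $j\le j'$.

Call a window \emph{marked} if it occurs in $H$. Call a node $I$ \emph{thin} if fewer than $\beta|I|$ of its windows are marked. The \emph{spread} of $I$ is the largest difference $j'-j$ over pairs $(w,j),(w',j')\in H$ with $w,w'\in I$, or zero if there are none. Call $I$ \emph{steep} if its spread exceeds $|I|/\beta$.

The maximal thin nodes are disjoint, so together they contain at most $\beta W$ marked windows. The maximal steep nodes are also disjoint. By monotonicity their spreads sum to at most $N$, so their total length is at most $\beta N$. Thus at most $\beta(W+N)$ marked windows have a thin or steep ancestor. They contain at most $6\beta n$ survivors. Call all other marked windows \emph{visible}.

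\emph{Most visible windows are found.} Call a visible window \emph{unlucky} if one of its ancestors has no marked sample. No ancestor is thin, so this has probability at most
\[
(h+1)(1-\beta)^R\le(h+1)/\log^2n\le2/\log n .
\]
By Markov's inequality, with probability at least $1-2/(\beta\log n)$ there are at most $\beta W$ unlucky windows. They contain at most $4\beta n$ survivors.

Let $(w,j)\in H$, with $w$ visible and not unlucky. Every ancestor $I$ of $w$ has a sample $w'$ with $(w',j')\in H$ for some $j'$. Then $j'\in\Lambda_{w'}$, and $|j'-j|\le|I|/\beta$ because $I$ is not steep. So every ancestor accepts $j$, and the search reaches $w$ unless it gives up. Together with Lemma~\ref{lem:forward}, the number of missed survivors is at most $(18+2+6+4)\beta n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Let $\Gamma=\Gamma_0^2$ and $S_i=(S^{(d_1)}_i,S^{(d_2)}_i)$. A monotone matching for $S$ is one for each component. Part (a) uses the sets $F^{-1}(i)$ of the first component. Part (b) uses the search on the second component. The bounds follow from Lemmas~\ref{lem:forward} and~\ref{lem:search}, since $30\beta\le\eta$.
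\end{proof}

\section{Locally Decodable Codes with Linear-Time Encoding}\label{sec:base}

This section proves Theorem~\ref{thm:base}. Let $\lambda=\sqrt{\log k\log\log k}$, and let $q$ be the least prime with $q\ge2^\lambda$. With $C=\lceil4c_0\rceil+4$, put
\[
K=q-1,\qquad\nu=\lfloor\log k/\log q\rfloor-C,\qquad s=\lceil\log k\rceil,\qquad s'=s-\nu .
\]
We have $\nu\le\sqrt{\log k/\log\log k}$ and $\nu\to\infty$. For large $k$ it follows that
\begin{equation}\label{eq:params}
\nu^2=o(s),\qquad s^\nu\le q^2,\qquad s\nu\le K .
\end{equation}
Time $q^{O(1)}$ is within the budget of the local decoder.

\subsection{A Multiplicity Code on the Torus}

Let $\T=(\F_q^*)^\nu$. Let $\mathcal R_s=\F_q[Z_1,\dots,Z_\nu]/\langle Z_1,\dots,Z_\nu\rangle^s$, represented by the polynomials of total degree less than $s$. Define $\mathcal R_{s'}$ in the same way. For $e\in\{0,\dots,K-1\}^\nu$ write $x^e=\prod_ix_i^{e_i}$ and $(1+Z)^e=\prod_i(1+Z_i)^{e_i}$.

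A message is a family $(w_x)_{x\in\T}$ of elements of $\mathcal R_{s'}$. Its codeword $(c_x)_{x\in\T}$, with entries in $\mathcal R_s$, is computed in four steps.
\begin{enumerate}
\item Find the unique $\hat w_e\in\mathcal R_{s'}$ with $w_x=\sum_ex^e\hat w_e$, by an inverse Fourier transform.
\item Let $p_e$ be the polynomial of degree less than $s'$ that represents $(1+Z)^e\hat w_e$ in $\mathcal R_{s'}$.
\item Let $\hat c_e=(1+Z)^{-e}p_e$, computed in $\mathcal R_s$.
\item Let $c_x=\sum_ex^e\hat c_e$.
\end{enumerate}
The terms of $\hat c_e$ of degree less than $s'$ equal $\hat w_e$. So the terms of $c_x$ of degree less than $s'$ equal $w_x$, and the code is systematic. By~\eqref{eq:params} its rate is
\[
\binom{s'-1+\nu}{\nu}\Big/\binom{s-1+\nu}{\nu}\ \ge\ (s'/s)^\nu\ \ge\ 1-\nu^2/s=1-o(1).
\]

\begin{lemma}\label{lem:repair}
Suppose the entries at no more than $q^{\nu-3}/100$ points of $\T$ are corrupted. Then any $c_x$ can be computed with probability at least $0.99$ in time $q^{O(1)}$.
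\end{lemma}

\begin{proof}
Consider the polynomial
\[
f(X)=\sum_eX^e\,p_e(X_1^K-1,\dots,X_\nu^K-1).
\]
Its degree is at most $\nu(K-1)+K(s'-1)<K(s-1)$. Since $q\ge s$, we have $(1+Z_i)^q=1$ in $\mathcal R_s$, and hence $(1+Z_i)^{-K}=1+Z_i$. For $x\in\T$, the substitution $X_i\mapsto x_i/(1+Z_i)$ therefore sends $X_i^K-1$ to $Z_i$, and sends $f$ to $c_x$. This substitution is an isomorphism from $\F_q[X]/\langle X_1-x_1,\dots,X_\nu-x_\nu\rangle^s$ to $\mathcal R_s$, with inverse $Z_i\mapsto x_i/X_i-1$. So knowing $c_x$ is equivalent to knowing the Taylor expansion of $f$ at $x$ below order $s$.

Choose $v\in\F_q^\nu$ uniformly. For every direction $u\in v+\{0,\dots,s-1\}^\nu$ and every $t\in\F_q^*$ with $x+tu\in\T$, read the entry at $x+tu$. There are at most $s^\nu q\le q^3$ candidate points, and each is uniform in $\F_q^\nu$. With probability at least $0.99$ none is corrupted. Assume this happens.

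Fix $u$. Each coordinate of $x+tu$ vanishes for at most one $t$, so at least $K-\nu$ values of $t$ are used. Each gives the univariate polynomial $f(x+Yu)$ modulo $(Y-t)^s$. By~\eqref{eq:params}, $s(K-\nu)\ge K(s-1)>\deg f$, so these residues determine $f(x+Yu)$.

For $j<s$, the coefficient of $Y^j$ is the value at $u$ of the degree-$j$ homogeneous part of the Taylor expansion at $x$. We know these values on a grid with $s$ points per side, which determines that part. This yields the Taylor expansion below order $s$, and hence $c_x$. All steps are polynomial arithmetic and linear algebra in dimension $q^{O(1)}$.
\end{proof}

We store $\lfloor\log q\rfloor$ message bits in each coefficient and use
\[
J=\Big\lceil k\Big/\big(K^\nu\dim\mathcal R_{s'}\,\lfloor\log q\rfloor\big)\Big\rceil
\]
independent copies of the code. By~\eqref{eq:params} and the choice of $\nu$, we have $q^{C-3}\le J\le q^{O(1)}$. The \emph{record} at $x$ lists $c_x$ for all $J$ copies, using $\lceil\log q\rceil$ bits per coefficient. The records have total length $(1+o(1))k$.

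\begin{lemma}\label{lem:fast}
After polynomial preprocessing, all records can be computed in time $O(k)$.
\end{lemma}

\begin{proof}
We first count operations for one copy. Take a power of two in $(q^3,2q^3]$. By Linnik's theorem~\cite{Lin44} there is a prime $q'\le q^{O(1)}$ congruent to $1$ modulo it. Consider the convolution over $\F_q$ of a vector of length $a\le q$ with a fixed vector of length at most $2a$. Lifted to the integers, its entries are less than $q^3<q'$. A radix-two Fourier transform modulo $q'$ therefore computes it with $O(a\log2a)$ \emph{basic operations}. By these we mean additions and multiplications by constants modulo $q$ or $q'$, and reductions modulo $q$.

By Bluestein's method~\cite{Blu70}, with the identity $ij=\binom{i+j}2-\binom i2-\binom j2$, a Fourier transform of length $K$ over $\F_q$ is one such convolution and two diagonal scalings. Steps 1 and 4 apply these transforms along $\nu$ axes, at a cost of $O(\nu\log q)$ basic operations per coefficient.

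Steps 2 and 3 multiply by $(1+Z_i)^{\pm e_i}$ for one $i$ at a time. For each fixed monomial in the other variables, this is a truncated univariate product of length at most $s$. These steps cost $O(\nu\log s)$ per coefficient. So one copy is encoded by a fixed sequence of $O(n_0\log k)$ basic operations, where $n_0=K^\nu\dim\mathcal R_s$. We write this sequence down during preprocessing.

All numbers involved have $O(\log q)$ bits. Pack corresponding numbers from $\kappa=\Theta(\log k/\log q)$ copies into a word of at most $\frac13\log k$ bits. Tables of total size $O(k^{2/3})+k^{1/3}q^{O(1)}=o(k)$ then perform any basic operation on $\kappa$ copies with one lookup. Since $J\ge\kappa$, the time is
\[
O\big((J/\kappa)\,n_0\log k\big)=O(Jn_0\log q)=O(k).
\]
Packing and unpacking also take time $O(k)$.
\end{proof}

\subsection{From Records to Bits}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
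To \emph{protect} a string means to encode it by Lemma~\ref{lem:spielman} with parameter $\gamma/10$. Let $\tau_0$ be the error fraction from that lemma and put $\tau=\tau_0^2/2$.

\emph{Encoding.} Use the graph of Lemma~\ref{lem:sampler} with $D=q^4$, $B=1$ and $r=\lceil\sqrt{K^\nu/D}\rceil$. It has $(1+o(1))K^\nu$ blocks. Assign the records to distinct blocks, and put all-zero records on the remaining ones. A record has at least $J\ge q\Delta$ bits, so we can protect it with a code whose length is a multiple of $\Delta$. Cut the result into $\Delta$ equal pieces and send one along each edge. Protect the contents of each bundle, and let $z$ be the concatenation of the protected bundles. The codeword is obtained by protecting $z$.

Its length is at most $(1+\gamma/5)^3(1+o(1))k\le(1+\gamma)k$. Encoding takes time $O(k)$ by Lemmas~\ref{lem:spielman} and~\ref{lem:fast}, with the routing of bits tabulated in advance.

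\emph{Global decoding.} With at most $\tau k$ errors, the last protection lets us recover $z$ in time $O(k)$. All encodings were systematic, so the message bits stand at fixed positions of $z$.

\emph{Local decoding.} The local decoder reads only the prefix holding $z$. Since $|z|\ge k$, at most a $\tau_0^2/2$ fraction of it is corrupted. Hence at most a $\tau_0/2$ fraction of the protected bundles contain more than a $\tau_0$ fraction of errors. All others decode correctly.

To read a record, decode its $\Delta$ neighboring bundles, collect its pieces and decode the result. This succeeds if at most a $\tau_0$ fraction of these bundles are wrong. By Lemma~\ref{lem:sampler} with $a=\tau_0/2$, the number of records that are read wrongly is at most
\[
\frac{8}{q^4\tau_0^2}\cdot2K^\nu\ \le\ \frac{q^{\nu-3}}{100}.
\]
Which records these are depends only on the received word. Lemma~\ref{lem:repair}, applied to the relevant copy, therefore recovers the entry containing any requested message bit with probability at least $0.99$.

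Records and bundles have $q^{O(1)}$ bits. The local decoder can thus find $q$, construct the two small codes, list the edges it needs and carry out all decoding in time $q^{O(1)}=2^{O(\sqrt{\log k\log\log k})}$.
\end{proof}

\end{document}
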